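\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Ezero}{\mathbb{E}_0}
\newcommand{\Eone}{\mathbb{E}_1}
\newcommand{\ET}{\mathbb{E}_{\mathbb{T}}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\Hyp}{\Delta^1_1}
\newcommand{\from}{\colon}
\newcommand{\res}{\upharpoonright}
\newcommand{\cat}{{}^\smallfrown}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
  We show that the linearly ordered initial segment of the Borel reducibility hierarchy given by the
  dichotomy theorems of Silver, Harrington--Kechris--Louveau, and Kechris--Louveau does not end at
  $\Eone$. There is a treeable $K_\sigma$ equivalence relation, strictly above $\Eone$, which embeds
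  continuously into every non-hypersmooth Borel equivalence relation reducible to it. Under a
  topological assumption on the treeing, the same relation is the only obstruction to decomposing a
  treeable Borel equivalence relation into an essentially countable part and a hypersmooth part.
  With no such assumption, we show that this decomposition exists exactly when the relation is a
  countable union of smooth Borel subequivalence relations.
\end{abstract}

\title[A dichotomy beyond $\Eone$]{Profinite trees and a dichotomy beyond $\Eone$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

\subsection*{Basic notions}
Let $E$ and $F$ be equivalence relations on $X$ and $Y$. A map $\phi \from X \to Y$ is a
\emph{homomorphism} from $E$ to $F$ if $x \mathrel{E} x'$ implies $\phi(x) \mathrel{F} \phi(x')$, a
\emph{reduction} if the converse holds as well, and an \emph{embedding} if it is moreover injective.
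We write $E \le_B F$ when there is a Borel reduction, and $\Delta(X)$ for equality on $X$.

An equivalence relation is \emph{finite} or \emph{countable} if its classes are. A Borel equivalence
relation is \emph{smooth} if it is Borel reducible to $\Delta(2^\N)$, and \emph{essentially
countable} if it is Borel reducible to a countable Borel equivalence relation. It is
\emph{$\sigma$-smooth} if it is the union of a sequence of smooth Borel subequivalence relations,
\emph{hypersmooth} if the sequence can be chosen increasing, and \emph{hyperfinite} if its terms can
moreover be chosen finite. We write $\Ezero$ and $\Eone$ for eventual equality of sequences in
$2^\N$ and $(2^\N)^\N$.

The path metric of a graph $G$ is denoted by $d_G$, with $d_G(x,y) = \infty$ when no path joins $x$
to $y$. We write $E_G$ for the relation of being at finite distance. A \emph{forest} is an acyclic
graph. The \emph{treeable} equivalence relations are those of the form $E_G$, where $G$ is a Borel
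forest on a Polish space. Vertices may have uncountably many neighbors.

\subsection*{An initial segment}
The theorems of Silver [Sil80], Harrington--Kechris--Louveau [HKL90], and Kechris--Louveau [KL97]
show that the chain
\[
  \Delta(1) <_B \Delta(2) <_B \cdots <_B \Delta(\N) <_B \Delta(2^\N) <_B \Ezero <_B \Eone
\]
is an initial segment of the Borel reducibility hierarchy. That is, every Borel equivalence relation
on a non-empty Polish space which is reducible to one of its terms is bireducible with one of its
terms. Hjorth--Kechris [HK01] showed that $\Eone$ can be replaced with $\Ezero^\N$.

By [KL97, Theorem 2], no Borel equivalence relation strictly above $\Ezero$ is comparable with all
others. This does not prevent there from being further relations below which the hierarchy is
linear, but to our knowledge, none has been found above $\Eone$. Our main result provides one.

\subsection*{Profinite trees}
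A \emph{profinite tree} is the inverse limit of a sequence of finite trees along maps sending edges
to edges. It is a closed forest on a compact space, and can have continuum many components.

We will be concerned with the following example. Let $T_0$ be a single edge. Given $T_n$, choose a
vertex $v_n$ of $T_n$, form $T_{n+1}$ by gluing two copies of $T_n$ together at $v_n$, and map each
copy identically onto $T_n$. Make the choices so that every vertex of every $T_m$ is the image of
$v_n$ for some $n \ge m$. Let $\T$ be the resulting profinite tree, $\V$ its space of vertices, and
$\ET$ its connectedness relation. Then $\ET$ is treeable and $K_\sigma$, and we will see that
$\Eone$ embeds continuously into it.

\begin{introtheorem} \label{intro:successor}
  Suppose that $X$ is a Polish space and $E$ is a Borel equivalence relation on $X$ such that
  $E \le_B \ET$, or more generally, such that $E \le_B E_G$ for some Borel subgraph $G$ of a
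  profinite tree. Then precisely one of the following conditions is satisfied:
  \begin{enumerate}
    \item The relation $E$ is hypersmooth.
    \item There is a continuous embedding of $\ET$ into $E$.
  \end{enumerate}
  In particular, the chain
  \[
    \Delta(1) <_B \cdots <_B \Delta(\N) <_B \Delta(2^\N) <_B \Ezero <_B \Eone <_B \ET
  \]
  is an initial segment of the Borel reducibility hierarchy.
\end{introtheorem}

The more general hypothesis covers a large family. Clemens--Lecomte--Miller [CLM17] used Borel
subgraphs of profinite trees to produce equivalence relations of arbitrarily high essential
complexity. Theorem \ref{intro:successor} shows that all relations arising in this way are
comparable with $\ET$.

\subsection*{Treeable equivalence relations}
There are two familiar sources of Borel forests: locally countable ones, which give countable
equivalence relations, and those generated by a Borel function, which give hypersmooth ones
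[DJK94]. We say that a Borel equivalence relation $E$ \emph{splits} if there is an $E$-invariant
Borel set on which $E$ is essentially countable, and off which $E$ is hypersmooth. Our second result
says that a treeable relation which is not accounted for by these two sources contains a metric copy
of $\T$.

\begin{introtheorem} \label{intro:structure}
  Suppose that $W$ and $X$ are Polish spaces, $G$ is a Borel forest on $W$, $E$ is a Borel
  equivalence relation on $X$, and $\pi \from X \to W$ is a Borel reduction of $E$ to $E_G$. Then
  the following conditions are equivalent:
  \begin{enumerate}
    \item The relation $E$ splits.
    \item The relation $E$ is $\sigma$-smooth.
    \item There is no continuous homomorphism $\phi \from \V \to X$ from $\ET$ to $E$ such that
      $d_\T(a,b) \le d_G(\pi(\phi(a)), \pi(\phi(b)))$ whenever $a \mathrel{\ET} b$.
  \end{enumerate}
\end{introtheorem}

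To turn the homomorphism into an embedding, we impose a topological condition. Call a Borel forest
$G$ on a Polish space $W$ \emph{tempered} if $E_G$ is covered by countably many closed sets
$C \subseteq W \times W$ for which $d_G$ is bounded on $C \cap E_G$. This holds if $G$ is contained
in a forest $H$ whose iterates are $F_\sigma$, where the $n^{\mathrm{th}}$ iterate of $H$ is the set
of pairs joined by a walk of length $n$. Indeed, $d_G$ and $d_H$ then agree on $E_G$.

\begin{introtheorem} \label{intro:tempered}
  Suppose that $X$ is a Polish space and $E$ is a Borel equivalence relation on $X$ such that
  $E \le_B E_G$ for some tempered Borel forest $G$. Then precisely one of the following conditions
  is satisfied:
  \begin{enumerate}
    \item The relation $E$ splits.
    \item There is a continuous embedding of $\ET$ into $E$.
  \end{enumerate}
\end{introtheorem}

The closest earlier result is [CLM14, Theorem 2], which was motivated by a question of Hjorth
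[Hjo08]. It states that if $G$ is contained in a forest with $F_\sigma$ iterates, then $E$ is either
essentially countable or contains a continuous copy of $\Eone$. Theorem \ref{intro:tempered} refines
this (see Remark \ref{remark:CLM}), and shows that $\Eone$ is the exact source of the failure of
essential countability unless the strictly larger relation $\ET$ is present. De Rancourt--Miller
[dRM21] obtained the dichotomy between essential countability and $\Eone$ for all $\sigma$-smooth
relations. Theorem \ref{intro:structure} determines the structure of the treeable relations in their
class. We do not know whether temperedness can be omitted from Theorem \ref{intro:tempered}.

\subsection*{Countable unions}
Although $\Eone$ is not Borel reducible to the orbit equivalence relation of any Borel action of a
Polish group [KL97, Theorem 4.2], it is a countable union of smooth relations. In contrast, $\ET$
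cannot be built up from simpler relations in this way.

\begin{introtheorem} \label{intro:unions}
  Suppose that $X$ is a Polish space and $E$ is an equivalence relation on $X$ which is the union of
  Borel subequivalence relations $E_n$, for $n \in \N$. If $\ET \le_B E$, then $\ET \le_B E_n$ for
  some $n \in \N$.
\end{introtheorem}

It follows that if one starts with the Borel equivalence relations reducible to orbit equivalence
relations, then no transfinite iteration of countable unions reaches a relation above $\ET$.

\subsection*{Methods}
Given two points $x$ and $y$ in the same component of a forest, we ask whether some vertex between
them is hyperarithmetic both in $x$ and in $y$. If this is always so, then a single Borel function
accounts for all but countably many edges of each component, and the relation splits. If not, then
the Gandy--Harrington topology provides a family of paths which can be perturbed while either
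endpoint is held fixed. Such paths can be assembled into a copy of any profinite tree.

Several ingredients have precedents. Our use of the Gandy--Harrington topology follows [HKL90] and
[KL97]. Effective methods were applied to treeings in [Hjo08], and to graphs generated by Borel
functions in [Tho20]. Inverse limits of finite trees appear in [CLM17] and, in connection with
continua, in [CR22]. Proposition \ref{prop:hyperfinite} is a special case of results in
[CLM17, \S2].

\subsection*{Organization}
The background material is collected in \S\ref{section:preliminaries}. The elementary properties of
profinite trees are in \S\ref{section:profinite}. In \S\ref{section:Baire}, we give a general
construction of copies of profinite trees, use it to see that $\ET$ is not $\sigma$-smooth, and prove
Theorem \ref{intro:unions}. The technical dichotomy is in \S\ref{section:dichotomy}. We deduce
Theorems \ref{intro:structure} and \ref{intro:tempered} in \S\ref{section:treeable}, and Theorem
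\ref{intro:successor} in \S\ref{section:segment}.

\section{Preliminaries} \label{section:preliminaries}

Here we state the known facts on which we rely. A \emph{geodesic} in a forest is an injective path.
Any two connected vertices are joined by a unique geodesic, and every walk without backtracking is a
geodesic.

\begin{proposition} \label{prop:metric}
  Suppose that $G$ is a Borel forest on a Polish space. Then $d_G$ and $E_G$ are Borel.
\end{proposition}

\begin{proof}
  The map sending a geodesic of length $n$ to its pair of endpoints is a Borel injection, so its
  image is Borel by [Kec95, Corollary 15.2].
\end{proof}

\begin{theorem}[Lusin--Novikov] \label{thm:LN}
  A Borel subset of a product of two Polish spaces whose vertical sections are countable has Borel
  projection onto the first factor, and is a countable union of graphs of Borel functions defined on
  this projection.
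\end{theorem}

\begin{proof}
  This is [Kec95, Theorem 18.10].
\end{proof}

\begin{proposition} \label{prop:extension}
  Suppose that $W$ is a Polish space. Then every partial function from $W$ to $W$ with analytic
  graph extends to a Borel function $f \from W \to W$.
\end{proposition}

\begin{proof}
  The pre-images of an open set and its complement are disjoint analytic sets, so they are separated
  by a Borel set. The function is therefore Borel on its domain, and [Kec95, Theorem 12.2] applies.
\end{proof}

\begin{proposition} \label{prop:reflection}
  Suppose that $F$ is a Borel equivalence relation on a Polish space. Then every analytic set on
  which $F$ is countable is contained in a Borel set on which $F$ is countable.
\end{proposition}

\begin{proof}
  The property in question is $\mathbf{\Pi}^1_1$-on-$\mathbf{\Sigma}^1_1$ by the
  Mazurkiewicz--Sierpi\'nski theorem [Kec95, \S29], so the first reflection theorem
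  [Kec95, Theorem 35.10] applies.
\end{proof}

The \emph{tail equivalence relation} of a function $f \from W \to W$ relates $v$ and $w$ when
$f^m(v) = f^n(w)$ for some $m, n \in \N$.

\begin{theorem}[Dougherty--Jackson--Kechris] \label{thm:tail}
  The tail equivalence relation of a Borel function on a Polish space is hypersmooth.
\end{theorem}

\begin{proof}
  This is contained in [DJK94, Theorem 8.1].
\end{proof}

\begin{proposition} \label{prop:closure}
  Hypersmoothness and $\sigma$-smoothness pass downward along Borel reductions, and every Borel
  equivalence relation which splits is $\sigma$-smooth.
\end{proposition}

\begin{proof}
  For the first assertion, pull back the witnessing sequence. The second follows, because every
  countable Borel equivalence relation is a countable union of graphs of Borel involutions, by the
  proof of [FM77, Theorem 1].
\end{proof}

\begin{theorem}[Silver, Harrington--Kechris--Louveau, Kechris--Louveau] \label{thm:chain}
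  A Borel equivalence relation $E$ on a non-empty Polish space is hypersmooth if and only if
  $E \le_B \Eone$. In this case, $E$ is Borel bireducible with exactly one of $\Delta(1), \Delta(2),
  \ldots, \Delta(\N)$, $\Delta(2^\N)$, $\Ezero$, and $\Eone$, and if $E \not\le_B \Ezero$, then
  $\Eone$ embeds continuously into $E$.
\end{theorem}

\begin{proof}
  Combine [Sil80], [HKL90, Theorem 1.1], and [KL97, Theorem 1 and Propositions 1.1 and 1.3].
\end{proof}

The remaining two facts concern points of finite powers of $\N^\N$, and both relativize to any
parameter. We write $\Hyp(x)$ for the countable set of points which are $\Hyp$ in $x$.

\begin{theorem}[Kleene] \label{thm:Kleene}
  The relation $w \in \Hyp(x)$ is transitive and $\Pi^1_1$. If $\{w\}$ is $\Sigma^1_1(x)$, then
  $w \in \Hyp(x)$.
\end{theorem}

\begin{proof}
  These facts can be found in [Mos09, \S3E and \S4D].
\end{proof}

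The \emph{Gandy--Harrington topology} on $(\N^\N)^n$ has the $\Sigma^1_1$ sets as a basis. Let
$\Omega_n$ be the set of $x \in (\N^\N)^n$ for which $\omega_1^x = \omega_1^{\mathrm{CK}}$. Note that
this property passes from a tuple to its subtuples.

\begin{theorem}[Gandy, Harrington] \label{thm:GH}
  The set $\Omega_n$ is $\Sigma^1_1$, it meets every non-empty $\Sigma^1_1$ subset of $(\N^\N)^n$,
  and the Gandy--Harrington topology on $\Omega_n$ is Polish.
\end{theorem}

\begin{proof}
  These facts can be found in [Gao09, \S1.8 and Appendix A].
\end{proof}

\section{Profinite trees} \label{section:profinite}

Suppose that $S_n$ is a finite tree with at least one edge and $q_n \from S_{n+1} \to S_n$ is a map
sending adjacent vertices to adjacent vertices, for all $n \in \N$. The vertices of the associated
profinite tree $S$ are the elements of the compact space
\[
  V(S) = \Big\{ x \in \prod_{n \in \N} V(S_n) \Bigm| \forall n \in \N \ q_n(x_{n+1}) = x_n \Big\},
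\]
and $x$ and $y$ are adjacent if $x_n$ and $y_n$ are adjacent for all $n \in \N$. We regard edges as
unordered pairs, and write $e_n$ for the image in $S_n$ of an edge $e$ of $S$. A \emph{bipartition}
of a graph assigns a \emph{side} $i < 2$ to each vertex, so that adjacent vertices lie on different
sides. We fix a bipartition of $S_0$ and pull it back to each $S_n$ and to $S$.

\begin{proposition} \label{prop:distance}
  Suppose that $S$ is a profinite tree. Then $S$ is a closed forest, and for all $x, y \in V(S)$,
  the sequence $(d_{S_n}(x_n, y_n))_{n \in \N}$ is non-decreasing with supremum $d_S(x,y)$.
  Consequently, the sets $\{ (x,y) \mid d_S(x,y) \le k \}$ are closed, and every Borel subgraph of
  $S$ is tempered.
\end{proposition}

\begin{proof}
  Clearly $S$ is closed. The vertices of a cycle would have distinct images in some $S_n$, so $S$ is
  a forest. As the bonding maps send walks to walks of the same length, the sequence is
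  non-decreasing and bounded by $d_S(x,y)$. If its supremum $k$ is finite, then for all sufficiently
  large $n$, the map $q_n$ sends the geodesic from $x_{n+1}$ to $y_{n+1}$ onto the geodesic from
  $x_n$ to $y_n$. These geodesics determine a path of length $k$ from $x$ to $y$. Finally, if $G$ is
  a subgraph of $S$, then $d_G$ and $d_S$ agree on $E_G$.
\end{proof}

\begin{proposition} \label{prop:Eone}
  There is a profinite tree $S$ for which $\Eone$ embeds continuously into $E_S$.
\end{proposition}

\begin{proof}
  We index the trees by $n \ge 1$. The vertices of $S_n$ are the pairs $(m, s)$, where $m \le n$ and
  $s \from [m,n) \to 2^n$. When $m < n$, we join $(m,s)$ to $(m+1, s \res [m+1,n))$. This is a tree
  with root $(n, \emptyset)$. Let $q_n$ send each vertex $(m,s)$ of $S_{n+1}$ with $m \le n$ to
  $(m, (s(i) \res n)_{m \le i < n})$, and send the root of $S_{n+1}$ to any neighbor of the root of
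  $S_n$. Then $q_n$ sends edges to edges.

  Define a continuous injection $\phi \from (2^\N)^\N \to V(S)$ by
  $\phi(x)_n = (0, (x(i) \res n)_{i < n})$. The distance between $\phi(x)_n$ and $\phi(y)_n$ is
  $2m$, where $m \le n$ is least such that $x(i) \res n = y(i) \res n$ for all $i \in [m,n)$. These
  distances are bounded exactly when $x \mathrel{\Eone} y$, so $\phi$ is a reduction by Proposition
  \ref{prop:distance}.
\end{proof}

We include a direct proof of the following consequence of [CLM17, \S2].

\begin{proposition}[Clemens--Lecomte--Miller] \label{prop:hyperfinite}
  Suppose that $G$ is a Borel subgraph of a profinite tree $S$ and $B \subseteq V(S)$ is a Borel set
  on which $E_G$ is countable. Then $E_G \res B$ is hyperfinite.
\end{proposition}

\begin{proof}
  Let $C \supseteq B$ be the union of the $G$-geodesics between points of $B$. Then $E_G$ is
  countable on $C$, and $C$ is Borel by Theorem \ref{thm:LN}. The graph $H = G \res C$ is locally
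  countable and generates $E_G \res C$. By Theorem \ref{thm:LN} again, we can assign a number
  $i(x,y) \in \N$ to each ordered pair of $H$-adjacent vertices in a Borel fashion, so that
  $y \mapsto i(x,y)$ is injective for all $x \in C$.

  Call such a pair $(x,y)$ \emph{$n$-good} if $y_n \neq z_n$ for each of the finitely many
  $H$-neighbors $z$ of $x$ with $i(x,z) < i(x,y)$. Let $H_n$ consist of the edges $\{x,y\}$ of $H$
  for which both $(x,y)$ and $(y,x)$ are $n$-good. These Borel graphs increase to $H$. Distinct
  $H_n$-neighbors of a vertex have distinct images in $S_n$, so the map $x \mapsto x_n$ sends
  geodesics of $H_n$ to geodesics of $S_n$. It is therefore injective on each component of $H_n$, so
  these components are finite.
\end{proof}

We now fix notation for $\T$. The required choice of $(v_n)_{n \in \N}$ can be made by bookkeeping,
since the bonding maps are surjective. Identify the edges of $T_n$ with the elements of $2^n$, by
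letting $s \cat (j)$ denote the edge $s$ in the $j^{\mathrm{th}}$ copy of $T_n$ within $T_{n+1}$. The
edges of $\T$ are then identified with the elements of $2^\N$. For $i < 2$, let $\V_i$ be the clopen
set of vertices on side $i$, and let $\partial_i$ send each edge of $T_n$ or $\T$ to its endpoint on
side $i$. We write $\calN_s$ for the set of elements of $2^\N$ extending $s$.

If $t, t' \in 2^n$ and $u \in 2^m$, then $t \cat u$ and $t' \cat u$ are the edges $t$ and $t'$ in a
single copy of $T_n$ within $T_{n+m}$. Proposition \ref{prop:distance} therefore gives
\begin{equation} \label{equation:copies}
  d_\T(\partial_0(t \cat \gamma), \partial_0(t' \cat \gamma)) =
    d_{T_n}(\partial_0(t), \partial_0(t')) \quad \text{for all } \gamma \in 2^\N.
\end{equation}

\section{Baire category results} \label{section:Baire}

A \emph{branching system} consists of a non-empty Polish space $P$, Polish spaces $Z_0$ and $Z_1$,
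continuous open maps $\partial_i \from P \to Z_i$, and continuous maps $\tau_i$ from $P$ to a Polish
space, for $i < 2$, subject to the following \emph{branching condition}: for all $i < 2$, every
non-empty open subset of $P$ contains points $p$ and $p'$ such that
\[
  \partial_i(p) = \partial_i(p') \quad \text{and} \quad \tau_i(p) \neq \tau_i(p').
\]
One should think of $p$ as a path with endpoints $\partial_0(p)$ and $\partial_1(p)$, and of
$\tau_i(p)$ as the direction in which it leaves $\partial_i(p)$. Replacing $P$ with a non-empty open
subset yields another branching system. For the next three propositions, we fix a branching system
and let $Z$ be the disjoint union of $Z_0$ and $Z_1$.

Suppose that $S$ is a forest with a bipartition. A \emph{placement} of $S$ is a function $h$ sending
edges to $P$ and vertices on side $i$ to $Z_i$, such that $\partial_i(h(e)) = h(v)$ whenever $v$ is
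the endpoint of $e$ on side $i$. It is \emph{reduced} if $\tau_i(h(e)) \neq \tau_i(h(f))$ whenever
$e$ and $f$ are distinct edges with the same endpoint on side $i$. When $S$ is finite, we give the
set of placements the topology inherited from the product. It has a basis of \emph{boxes}, that is,
sets of the form $\{ h \mid \forall a \ h(a) \in U_a \}$, where $a$ ranges over the vertices and edges
of $S$ and each $U_a$ is open.

\begin{proposition} \label{prop:open}
  Suppose that $S$ is a finite tree with a bipartition and $a$ is a vertex or edge of $S$. Then the
  map $h \mapsto h(a)$ is open on the space of placements of $S$.
\end{proposition}

\begin{proof}
  We show that the image of a box, given by sets $U_b$, is open. The proof is by induction on the
  number of edges, the case of a single vertex being trivial. Suppose that $e$ is an edge, with
  endpoint $u_i$ on side $i$. Deleting $e$ leaves two trees. Let $O_i$ be the set of values taken at
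  $u_i$ by those placements of the tree containing $u_i$ which respect the sets $U_b$. This set is
  open by the induction hypothesis. The set of values taken at $e$ by elements of the box is
  $O = U_e \cap \partial_0^{-1}(O_0) \cap \partial_1^{-1}(O_1)$, and the set of values taken at $u_i$
  is $\partial_i(O)$. These sets are open.
\end{proof}

\begin{proposition} \label{prop:dense}
  Suppose that $S$ is a finite tree with a bipartition and $D \subseteq P$ is dense and open. Then
  the set of reduced placements of $S$ sending every edge into $D$ is dense and open.
\end{proposition}

\begin{proof}
  For each edge $e$, Proposition \ref{prop:open} shows that the open set $\{ h \mid h(e) \in D \}$ is
  dense. It remains to show that if $e$ and $f$ are distinct edges with the same endpoint $v$ on side
  $i$, then the open set of $h$ with $\tau_i(h(e)) \neq \tau_i(h(f))$ meets every non-empty box
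  $\calU$.

  By Proposition \ref{prop:open} and the branching condition, there exist $h, h' \in \calU$ such that
  $h(v) = h'(v)$ and $\tau_i(h(e)) \neq \tau_i(h'(e))$. Let $h''$ agree with $h'$ on $e$ and on the
  subtree which $e$ separates from $v$, and with $h$ elsewhere. Then $h''$ is a placement in $\calU$
  and $h''(f) = h(f)$, so one of $h$ and $h''$ is as required.
\end{proof}

Given $b \in \N$, we say that a set $C \subseteq Z \times Z$ is \emph{$b$-bounded} if
$d_S(u,v) \le b$ whenever $h$ is a reduced placement of a finite tree $S$ and $u$ and $v$ are vertices
with $(h(u), h(v)) \in C$.

\begin{proposition} \label{prop:placement}
  Suppose that $S$ is a profinite tree, $D \subseteq P$ is comeager, and $C_j \subseteq Z \times Z$
  is closed and $b_j$-bounded for all $j \in \N$. Then there is a reduced placement $h$ of $S$,
  continuous on $V(S)$ and sending every edge into $D$, such that
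  \[
    (h(x), h(y)) \in C_j \Longrightarrow d_S(x,y) \le b_j
  \]
  for all $j \in \N$ and $x, y \in V(S)$.
\end{proposition}

\begin{proof}
  Fix compatible complete metrics on $P$, $Z_0$, and $Z_1$, and dense open sets $D_n \subseteq P$
  whose intersection is contained in $D$. We will construct placements $h_n$ of $S_n$, and open
  neighborhoods $U^n_a$ of $h_n(a)$ of diameter at most $2^{-n}$ for all vertices and edges $a$ of
  $S_n$, such that:
  \begin{enumerate}
    \item The closure of $U^{n+1}_a$ is contained in $U^n_{q_n(a)}$.
    \item If $e$ is an edge, then $U^n_e \subseteq D_n$.
    \item If $e$ and $f$ are distinct edges with the same endpoint on side $i$, then
      $\tau_i(U^n_e) \cap \tau_i(U^n_f) = \emptyset$.
    \item If $j \le n$ and $d_{S_n}(u,v) > b_j$, then $(U^n_u \times U^n_v) \cap C_j = \emptyset$.
  \end{enumerate}

  Sending all edges to a single element of $P$ gives a placement of $S_0$, so Proposition
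  \ref{prop:dense} yields a reduced placement $h_0$ sending every edge into $D_0$. Once stage $n$ is
  complete, the box of placements of $S_{n+1}$ given by the sets $U^n_{q_n(a)}$ is non-empty, as it
  contains $h_n \circ q_n$. By Proposition \ref{prop:dense}, it contains a reduced placement
  $h_{n+1}$ sending every edge into $D_{n+1}$. At each stage, all sufficiently small neighborhoods
  satisfy the finitely many requirements, since the placement is reduced, the maps $\tau_i$ are
  continuous, and each $C_j$ is closed and $b_j$-bounded.

  For each vertex or edge $a$ of $S$, let $h(a)$ be the unique element of
  $\bigcap_{n \in \N} U^n_{a_n}$. Then $h$ is continuous on $V(S)$. As $h(a) = \lim_n h_n(a_n)$ and
  the maps $\partial_i$ are continuous, $h$ is a placement. It sends every edge into $D$ by (2).
  Distinct edges of $S$ have distinct images in some $S_n$, so $h$ is reduced by (3). Finally, if
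  $b_j < d_S(x,y) \le \infty$, then Proposition \ref{prop:distance} yields $n \ge j$ with
  $d_{S_n}(x_n, y_n) > b_j$, so $(h(x), h(y)) \notin C_j$ by (4).
\end{proof}

Our first example of a branching system is $\T$ itself.

\begin{proposition} \label{prop:system}
  The spaces $P = 2^\N$ and $Z_i = \V_i$, together with the endpoint maps $\partial_i$ and the maps
  $\tau_i = \partial_{1-i}$, form a branching system.
\end{proposition}

\begin{proof}
  Every vertex $w$ of $T_{n+1}$ lies in one of the two copies of $T_n$, so every edge of $T_n$ at the
  image of $w$ lifts to an edge at $w$. By repeated lifting, it follows that
  \[
    \partial_i(\calN_s) = \{ x \in \V \mid x_m = \partial_i(s) \}
  \]
  for all $m \in \N$ and $s \in 2^m$. In particular, the continuous map $\partial_i$ is open.

  To check the branching condition in $\calN_s$, fix $n \ge m$ such that $v_n$ lies over
  $\partial_i(s)$, and lift $s$ to an edge $t \in 2^n$ at $v_n$. The edges $t \cat (0)$ and
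  $t \cat (1)$ have the same endpoint on side $i$, so the displayed equation yields
  $\alpha \in \calN_{t \cat (0)}$ and $\beta \in \calN_{t \cat (1)}$ with
  $\partial_i(\alpha) = \partial_i(\beta)$. As $\alpha$ and $\beta$ are distinct edges, their other
  endpoints differ.
\end{proof}

\begin{proposition} \label{prop:universal}
  Suppose that $S$ is a profinite tree and $A \subseteq 2^\N$ is a non-meager Borel set of edges of
  $\T$. Then there is a continuous map $\psi \from V(S) \to \V$, sending edges to edges in $A$, such
  that $d_\T(\psi(x), \psi(y)) = d_S(x,y)$ for all $x, y \in V(S)$.
\end{proposition}

\begin{proof}
  Restrict the system of Proposition \ref{prop:system} to a non-empty open set in which $A$ is
  comeager. A reduced placement of a tree in this system sends geodesics to walks in $\T$ without
  backtracking, so it preserves distances. The closed set $C_j = \{ (x,y) \mid d_\T(x,y) \le j \}$ is
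  therefore $j$-bounded. Apply Proposition \ref{prop:placement} to these sets and the trace of $A$,
  and let $\psi$ be the restriction of the resulting placement to $V(S)$. It does not increase
  distances because it sends edges to edges, and it does not decrease them by the choice of the sets
  $C_j$.
\end{proof}

\begin{remark} \label{remark:universal}
  Any such $\psi$ is an embedding of $E_S$ into $\ET$. So $\ET$ is universal among connectedness
  relations of profinite trees, and up to continuous bi-embeddability, it does not depend on
  $(v_n)_{n \in \N}$. By Proposition \ref{prop:Eone}, there is a continuous embedding of $\Eone$ into
  $\ET$.
\end{remark}

\begin{proposition} \label{prop:pigeonhole}
  Suppose that $(F_n)_{n \in \N}$ is a sequence of Borel equivalence relations on $\V$ whose union
  contains $\ET$. Then there exist $n \in \N$ and a continuous map $\psi \from \V \to \V$ which
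  preserves $d_\T$ and is a homomorphism from $\ET$ to $F_n$.
\end{proposition}

\begin{proof}
  There exists $n \in \N$ for which the set
  $A = \{ \alpha \in 2^\N \mid \partial_0(\alpha) \mathrel{F_n} \partial_1(\alpha) \}$ is non-meager.
  Apply Proposition \ref{prop:universal} to $\T$ and $A$, and use the transitivity of $F_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:unions}]
  Given a Borel reduction $\phi$ of $\ET$ to $E$, apply Proposition \ref{prop:pigeonhole} to the
  relations $F_n = (\phi \times \phi)^{-1}(E_n)$. Then $\phi \circ \psi$ is both a reduction of $\ET$
  to $E$ and a homomorphism from $\ET$ to $E_n$, so it is a reduction of $\ET$ to $E_n$.
\end{proof}

The last result of this section will show that the alternatives in our dichotomies are incompatible.

\begin{proposition} \label{prop:notsigmasmooth}
  Suppose that $E$ is a Borel equivalence relation on a Polish space $X$, $\rho \from E \to \N$ is a
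  Borel function which is a pseudometric on each $E$-class, and $\phi \from \V \to X$ is a Borel
  homomorphism from $\ET$ to $E$ such that $d_\T(a,b) \le \rho(\phi(a), \phi(b))$ whenever
  $a \mathrel{\ET} b$. Then $E$ is not $\sigma$-smooth. In particular, $\ET$ is not $\sigma$-smooth.
\end{proposition}

\begin{proof}
  Assume that $E$ is $\sigma$-smooth. After composing $\phi$ with a map given by Proposition
  \ref{prop:pigeonhole}, we can assume that it is a homomorphism from $\ET$ to a smooth Borel
  equivalence relation $F \subseteq E$. By (\ref{equation:copies}), the map
  $\theta = \phi \circ \partial_0$ is a homomorphism from $\Ezero$ to $F$. Every $\Ezero$-invariant
  Borel function into $2^\N$ is constant on a comeager set, so there exists $z \in X$ such that
  $\theta(\alpha) \mathrel{E} z$ for comeagerly many $\alpha$. There are then $r \in \N$ and
  $s \in 2^{<\N}$ for which the set
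  \[
    A = \{ \alpha \in 2^\N \mid \theta(\alpha) \mathrel{E} z \text{ and }
      \rho(\theta(\alpha), z) \le r \}
  \]
  is comeager in $\calN_s$.

  Applying Proposition \ref{prop:universal} to $\calN_s$ and a path with $2r + 4$ edges, viewed as
  the limit of a constant sequence, we obtain $\alpha, \beta \in \calN_s$ with
  $d_\T(\partial_0(\alpha), \partial_0(\beta)) > 2r$. By Proposition \ref{prop:distance}, there exist
  $n \in \N$ and extensions $t, t' \in 2^n$ of $s$ with
  $d_{T_n}(\partial_0(t), \partial_0(t')) > 2r$. Fix $\gamma \in 2^\N$ such that $t \cat \gamma$ and
  $t' \cat \gamma$ are both in $A$. Then (\ref{equation:copies}) gives
  \[
    2r < d_\T(\partial_0(t \cat \gamma), \partial_0(t' \cat \gamma))
      \le \rho(\theta(t \cat \gamma), \theta(t' \cat \gamma)) \le 2r,
  \]
  which is impossible. For the last assertion, let $\phi$ be the identity and $\rho = d_\T$.
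\end{proof}

\section{The main dichotomy} \label{section:dichotomy}

The theorems of the introduction which remain to be proved are all consequences of the following
statement.

\begin{theorem} \label{thm:main}
  Suppose that $W$ and $X$ are Polish spaces, $G$ is a Borel forest on $W$, $E$ is a Borel
  equivalence relation on $X$, and $\pi \from X \to W$ is a Borel reduction of $E$ to $E_G$. Then at
  least one of the following conditions is satisfied:
  \begin{enumerate}
    \item There are an $E$-invariant Borel set $X_0 \subseteq X$ and a Borel set $B \subseteq W$ on
      which $E_G$ is countable, such that $E \res X_0 \le_B E_G \res B$ and
      $E \res (X \setminus X_0)$ is hypersmooth.
    \item There is a continuous injective homomorphism $\phi \from \V \to X$ from $\ET$ to $E$ such
      that $d_\T(a,b) \le d_G(\pi(\phi(a)), \pi(\phi(b)))$ whenever $a \mathrel{\ET} b$, and which is
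      an embedding if $G$ is tempered.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Every Polish space is the image of a closed subset of $\N^\N$ under a continuous bijection
  [Kec95, Theorem 7.9]. Passing to the corresponding finer topologies preserves the Borel sets and
  temperedness, and only strengthens the conclusion. So we can assume that $W$ and $X$ are closed
  subsets of $\N^\N$. By Proposition \ref{prop:metric}, there is a parameter relative to which $W$,
  $X$, $E$, $G$, $E_G$, $d_G$, and $\pi$ are $\Hyp$. We relativize to it and omit it from the
  notation.

  Given distinct $E_G$-related vertices $u$ and $v$, let $\nu(u,v)$ be the neighbor of $u$ on the
  geodesic from $u$ to $v$. Each vertex of this geodesic is determined by its distances from $u$ and
  $v$. It follows that $\nu$ is $\Hyp$, and that $\Hyp(x)$ is \emph{convex} for all $x \in X$, meaning
  that it contains every geodesic whose endpoints it contains. Note also that $\pi(x) \in \Hyp(x)$.

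  Call a pair $(x,y) \in E$ \emph{centered} if some vertex of the geodesic from $\pi(x)$ to $\pi(y)$
  is in $\Hyp(x) \cap \Hyp(y)$.

  \begin{lemma} \label{lemma:centered}
    If every pair in $E$ is centered, then condition (1) holds.
  \end{lemma}

  \begin{proof}
    Let $R$ be the set of pairs $(w, w')$ for which there exists $x \in X$ such that
    \[
      w \mathrel{E_G} \pi(x), \quad w \notin \Hyp(x), \quad \text{and} \quad w' = \nu(w, \pi(x)).
    \]
    This set is analytic by Theorem \ref{thm:Kleene}. We claim that it is the graph of a partial
    function. Otherwise there are pairs $(w,w')$ and $(w,w'')$ in $R$, with witnesses $x$ and $y$,
    such that $w' \neq w''$. Then $w$ lies on the geodesic from $\pi(x)$ to $\pi(y)$, and
    $x \mathrel{E} y$ because $\pi$ is a reduction. Fix a vertex $u \in \Hyp(x) \cap \Hyp(y)$ on this
    geodesic. Then $w$ lies between $\pi(x)$ and $u$, or between $u$ and $\pi(y)$. By convexity, $w$
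    is in $\Hyp(x)$ or $\Hyp(y)$, contrary to the choice of $x$ and $y$.

    By Proposition \ref{prop:extension}, there is a Borel function $f \from W \to W$ whose graph
    contains $R$. Redefine $f(w)$ to be $w$ whenever it is not adjacent to $w$. Then the graph of $f$
    still contains $R$, and the tail equivalence relation of $f$ is contained in $E_G$. Let $H$ be the
    Borel set of pairs $(w,w')$ of adjacent vertices for which $f(w) \neq w'$ and $f(w') \neq w$.

    Suppose that $x \in X$ and $(w,w') \in H$ lies in the component of $\pi(x)$. By symmetry, we can
    assume that $w' = \nu(w, \pi(x))$. As $(w,w') \notin R$, it follows that $w \in \Hyp(x)$, so
    $w' \in \Hyp(x)$ by convexity. Thus the Borel set
    \[
      K = \{ (x, (w,w')) \in X \times H \mid w \mathrel{E_G} \pi(x) \}
    \]
    has countable vertical sections. By Theorem \ref{thm:LN}, its projection $X_0$ is Borel, and there
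    are Borel functions $g, g' \from X_0 \to W$ such that $(x, (g(x), g'(x))) \in K$ for all
    $x \in X_0$. The vertical section of $K$ at $x$ depends only on the $E$-class of $x$. So $X_0$ is
    $E$-invariant, and $E_G$ is countable on the analytic set $g(X_0)$. Proposition
    \ref{prop:reflection} yields a Borel set $B \supseteq g(X_0)$ on which $E_G$ is countable. As
    $g(x) \mathrel{E_G} \pi(x)$ for all $x \in X_0$, the map $g$ reduces $E \res X_0$ to $E_G \res B$.

    If $x \notin X_0$, then every edge in the component of $\pi(x)$ is of the form $\{w, f(w)\}$, so
    this component is a class of the tail equivalence relation of $f$. Therefore $\pi$ reduces
    $E \res (X \setminus X_0)$ to the latter relation, which is hypersmooth by Theorem \ref{thm:tail}.
  \end{proof}

  We can now assume that some pair $(x,y) \in E$ is not centered. Let $(w_k)_{k \le c}$ be the
  geodesic from $\pi(x)$ to $\pi(y)$. Let $Q$ be the set of tuples
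  $(x_0, u_0, x_1, u_1) \in (X \times W)^2$ such that $x_0 \mathrel{E} x_1$, $u_0 \neq u_1$, and
  \[
    d_G(\pi(x_i), u_i) \le c \quad \text{and} \quad \nu(u_i, u_{1-i}) \notin \Hyp(x_i, u_i)
  \]
  for both $i < 2$. This set is $\Sigma^1_1$ by Theorem \ref{thm:Kleene}. Equip $P = Q \cap \Omega_4$
  and $Z_0 = Z_1 = (X \times W) \cap \Omega_2$ with their Gandy--Harrington topologies, and for
  $p = (x_0, u_0, x_1, u_1)$ in $P$, set
  \[
    \partial_i(p) = (x_i, u_i) \quad \text{and} \quad \tau_i(p) = \nu(u_i, u_{1-i}).
  \]
  Here the target $W$ of $\tau_i$ retains the topology it inherits from $\N^\N$.

  \begin{lemma} \label{lemma:system}
    These spaces and maps form a branching system.
  \end{lemma}

  \begin{proof}
    Let $k$ be greatest with $w_k \in \Hyp(x)$, and let $l$ be least with $w_l \in \Hyp(y)$. As
    $(x,y)$ is not centered, convexity implies that $k < l$. Then $\nu(w_k, w_l) = w_{k+1}$ is not in
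    $\Hyp(x) = \Hyp(x, w_k)$, and $\nu(w_l, w_k) = w_{l-1}$ is not in $\Hyp(y) = \Hyp(y, w_l)$. So
    $(x, w_k, y, w_l) \in Q$. By Theorem \ref{thm:GH}, the set $P$ is non-empty, and $P$ and $Z_i$ are
    Polish, being open subsets of $\Omega_4$ and $\Omega_2$.

    Images and pre-images of $\Sigma^1_1$ sets under $\partial_i$ are $\Sigma^1_1$, so $\partial_i$ is
    open and continuous. Pre-images of basic open sets under $\tau_i$ are $\Sigma^1_1$, so $\tau_i$ is
    continuous. Finally, suppose that $U \subseteq P$ is $\Sigma^1_1$ and $p \in U$, and set
    $z = \partial_i(p)$. The set $\tau_i(U \cap \partial_i^{-1}(z))$ is $\Sigma^1_1(z)$ and contains
    the point $\tau_i(p)$, which is not in $\Hyp(z)$. By Theorem \ref{thm:Kleene}, it is not a
    singleton, which is the branching condition.
  \end{proof}

  \begin{lemma} \label{lemma:lowerbound}
    Suppose that $h$ is a reduced placement of a forest $S$ in this system, and write
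    $h(v) = (x_v, u_v)$ for each vertex $v$. If $v \mathrel{E_S} v'$, then
    $x_v \mathrel{E} x_{v'}$ and $d_G(\pi(x_v), \pi(x_{v'})) \ge d_S(v,v') - 2c$.
  \end{lemma}

  \begin{proof}
    Let $(a_k)_{k \le m}$ be the geodesic from $v$ to $v'$. For all $k < m$, the definition of $Q$
    ensures that $x_{a_k} \mathrel{E} x_{a_{k+1}}$, and that $u_{a_k}$ and $u_{a_{k+1}}$ are joined by
    a geodesic of positive length. As $h$ is reduced, the concatenation of these $m$ geodesics has no
    backtracking. Thus $d_G(u_v, u_{v'}) \ge m$, and the lemma follows from the triangle inequality.
  \end{proof}

  Let $Z$ be the disjoint union of $Z_0$ and $Z_1$. The maps $(x,u) \mapsto x$ and
  $(x,u) \mapsto \pi(x)$ are $\Hyp$, so they are continuous from $Z$ to $X$ and $W$. The set
  \[
    C_{=} = \{ ((x,u), (x',u')) \in Z \times Z \mid x = x' \}
  \]
  is therefore closed, and it is $2c$-bounded by Lemma \ref{lemma:lowerbound}. If $G$ is tempered,
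  then fix closed sets $D_j \subseteq W \times W$ covering $E_G$ and numbers $b_j \in \N$ such that
  $d_G \le b_j$ on $D_j \cap E_G$. For the same reasons, the set
  \[
    C_j = \{ ((x,u), (x',u')) \in Z \times Z \mid (\pi(x), \pi(x')) \in D_j \}
  \]
  is then closed and $(b_j + 2c)$-bounded. If $G$ is not tempered, then set $C_j = \emptyset$.

  Let $S_n$ be the tree obtained from $T_n$ by replacing every edge with a path of length $2c+1$. The
  bonding maps extend along these paths, giving a profinite tree $S$. The inclusions
  $V(T_n) \subseteq V(S_n)$ identify $\V$ with a subspace of $V(S)$, on which $d_S = (2c+1) d_\T$ by
  Proposition \ref{prop:distance}. Apply Proposition \ref{prop:placement} to $S$ and the sets $C_{=}$
  and $C_j$ to obtain a reduced placement $h$, and for each $a \in \V$, let $\phi(a) \in X$ be the
  first coordinate of $h(a)$. Then $\phi$ is continuous.

  Distinct points of $\V$ are at distance greater than $2c$ in $S$, so the conclusion of Proposition
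  \ref{prop:placement} for $C_{=}$ shows that $\phi$ is injective. If $a$ and $b$ are distinct and
  $\ET$-related, then Lemma \ref{lemma:lowerbound} shows that $\phi(a) \mathrel{E} \phi(b)$ and
  \[
    d_G(\pi(\phi(a)), \pi(\phi(b))) \ge (2c+1) d_\T(a,b) - 2c \ge d_\T(a,b).
  \]
  Finally, if $G$ is tempered and $\phi(a) \mathrel{E} \phi(b)$, then $(h(a), h(b)) \in C_j$ for some
  $j \in \N$. It follows that $d_S(a,b) \le b_j + 2c$, so $a \mathrel{\ET} b$. Thus condition (2)
  holds.
\end{proof}

\section{Treeable equivalence relations} \label{section:treeable}

We can now deduce the two theorems concerning general forests.

\begin{proof}[Proof of Theorem \ref{intro:structure}]
  Proposition \ref{prop:closure} gives $(1) \Rightarrow (2)$. Proposition \ref{prop:notsigmasmooth},
  applied with $\rho(x,y) = d_G(\pi(x), \pi(y))$, gives $(2) \Rightarrow (3)$. If (3) holds, then the
  second condition of Theorem \ref{thm:main} fails, so the first holds, and $E$ splits.
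\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:tempered}]
  At least one of the conditions holds by Theorem \ref{thm:main}. If both held, then $\ET$ would be
  $\sigma$-smooth by Proposition \ref{prop:closure}, contrary to Proposition
  \ref{prop:notsigmasmooth}.
\end{proof}

\begin{remark} \label{remark:CLM}
  Suppose that $E$ is as in Theorem \ref{intro:tempered} and is not essentially countable. If $E$
  splits, then its hypersmooth part is not Borel reducible to $\Ezero$, so $\Eone$ embeds continuously
  into $E$ by Theorem \ref{thm:chain}, applied in a finer Polish topology making this part clopen.
  Otherwise $\ET$ embeds continuously into $E$, hence so does $\Eone$ by Remark
  \ref{remark:universal}. This recovers [CLM14, Theorem 2].
\end{remark}

\section{The initial segment} \label{section:segment}

For subgraphs of profinite trees, the essentially countable part of a splitting is itself
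hypersmooth. This gives our main result.

\begin{proof}[Proof of Theorem \ref{intro:successor}]
  The two conditions are incompatible by Propositions \ref{prop:closure} and
  \ref{prop:notsigmasmooth}. To see that one of them holds, fix a Borel reduction of $E$ to $E_G$,
  where $G$ is a Borel subgraph of a profinite tree. Then $G$ is tempered by Proposition
  \ref{prop:distance}. So if $\ET$ does not embed continuously into $E$, then there are sets $X_0$ and
  $B$ as in the first condition of Theorem \ref{thm:main}. By Proposition \ref{prop:hyperfinite}, the
  relation $E_G \res B$ is hyperfinite, so $E \res X_0$ is hypersmooth. As $X_0$ is $E$-invariant and
  $E \res (X \setminus X_0)$ is hypersmooth, it follows that $E$ is hypersmooth.

  By Remark \ref{remark:universal} and Proposition \ref{prop:notsigmasmooth}, we have
  $\Eone <_B \ET$. Every Borel equivalence relation on a non-empty Polish space which is Borel
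  reducible to $\ET$ is either bireducible with $\ET$ or hypersmooth, and in the latter case Theorem
  \ref{thm:chain} shows that it is bireducible with one of the earlier terms of the chain.
\end{proof}

\section{References}

\noindent [CR22] W. J. Charatonik and R. P. Roe, \textit{Projective Fra\"{\i}ss\'{e} limits of
trees}, arXiv:2212.05167

\noindent [CLM14] J. D. Clemens, D. Lecomte and B. D. Miller, \textit{Essential countability of
treeable equivalence relations}, Adv. Math. 265 (2014), 1--31

\noindent [CLM17] J. D. Clemens, D. Lecomte and B. D. Miller, \textit{Dichotomy theorems for
families of non-cofinal essential complexity}, Adv. Math. 304 (2017), 285--299; arXiv:1412.8684

\noindent [DJK94] R. Dougherty, S. Jackson and A. S. Kechris, \textit{The structure of hyperfinite
Borel equivalence relations}, Trans. Amer. Math. Soc. 341 (1994), 193--225

\noindent [dRM21] N. de Rancourt and B. D. Miller, \textit{A dichotomy for countable unions of
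smooth Borel equivalence relations}, arXiv:2105.05362

\noindent [FM77] J. Feldman and C. C. Moore, \textit{Ergodic equivalence relations, cohomology, and
von Neumann algebras. I}, Trans. Amer. Math. Soc. 234 (1977), 289--324

\noindent [Gao09] S. Gao, \textit{Invariant descriptive set theory}, CRC Press, Boca Raton (2009)

\noindent [Hjo08] G. Hjorth, \textit{Selection theorems and treeability}, Proc. Amer. Math. Soc. 136
(2008), 3647--3653

\noindent [HK01] G. Hjorth and A. S. Kechris, \textit{Recent developments in the theory of Borel
reducibility}, Fund. Math. 170 (2001), 21--52

\noindent [HKL90] L. A. Harrington, A. S. Kechris and A. Louveau, \textit{A Glimm--Effros dichotomy
for Borel equivalence relations}, J. Amer. Math. Soc. 3 (1990), 903--928

\noindent [Kec95] A. S. Kechris, \textit{Classical descriptive set theory}, Graduate Texts in
Mathematics 156, Springer, New York (1995)

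\noindent [KL97] A. S. Kechris and A. Louveau, \textit{The classification of hypersmooth Borel
equivalence relations}, J. Amer. Math. Soc. 10 (1997), 215--242

\noindent [Mos09] Y. N. Moschovakis, \textit{Descriptive set theory}, second edition, Mathematical
Surveys and Monographs 155, Amer. Math. Soc., Providence (2009)

\noindent [Sil80] J. H. Silver, \textit{Counting the number of equivalence classes of Borel and
coanalytic equivalence relations}, Ann. Math. Logic 18 (1980), 1--28

\noindent [Tho20] R. Thornton, \textit{Orienting Borel graphs}, arXiv:2001.01319

\end{document}
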